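\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Global rigidity of complex parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

By a theorem of Wang [Wa], a compact connected complex manifold with trivial holomorphic tangent bundle is a quotient $\Gamma\backslash G$ of a simply connected complex Lie group by a discrete cocompact subgroup. Raghunathan [Ra] proved that it has no small deformations when $G$ is semisimple without a factor $SL_2(\C)$, and Winkelmann [Wi] that it has none exactly when its first Betti number vanishes. For $G=SL_2(\C)$, Ghys [Gh] found all the small deformations. His family was described globally in [GK] and [T1], and compared with the Teichm\"uller space in [J].

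These results leave open what a \emph{limit} of such complex structures can be. The corresponding problem was solved for projective spaces in [Si], for K\"ahler limits of irreducible compact Hermitian symmetric spaces in [HM], and for tori in [Ca]; for deformations of nilmanifolds see [Ro] and [We]. Local rigidity does not decide it, since even a flag manifold can degenerate [PP]. As far as we know, it had not been solved for any semisimple $G$. We solve it for every perfect $G$, with no hypothesis on the limit. It follows that a parallelizable manifold without small deformations has no deformations in the large. We also prove that every limit of Ghys manifolds is a Ghys manifold.

Lemma 1.2 below is modelled on the proof of Laufer's zero-or-infinity law [L], in the form given to it by Brinkschulte, Hill and Nacinovich [BHN]. There Cartan's formula shows that an annihilator is stable under vector fields, and vector fields are then used to lower the order of a zero. We carry out similar steps for sections of flat bundles on a compact manifold. The use of invariants of jets in \S1 goes back to Gromov [Gr] and Dumitrescu [D] (compare also [BCFN]), and the count of jets is Siegel's [S].

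\section{A Laufer theorem for equivariant maps}

Let $X$ be a compact connected complex manifold, $\tilde X$ its universal covering, and $\Gamma$ the group of deck transformations. Let $L$ be a connected complex linear algebraic group with Lie algebra $\fl$, and $\sigma:\Gamma\to L$ a homomorphism with Zariski dense image. An \emph{equivariant map} is a meromorphic map $F:\tilde X\dashrightarrow\PP(V)$, where $V$ is a finite dimensional rational $L$-module, such that $F(\gamma x)=\sigma(\gamma)F(x)$. Maps into $V$ are included through $V\subset\PP(V\oplus\C)$. A pair of equivariant maps is again one, by the Segre embedding. We write $\xi\cdot y$ for the value at $y$ of the vector field defined by $\xi\in\fl$.

We need one characteristic class. Let $S$ be a connected complex algebraic group with simple Lie algebra $\fs$ and Killing form $\kappa$, and let $K$ be a maximal compact subgroup, with Lie algebra $\mathfrak k$. The form $\operatorname{Im}\kappa([a,b],c)$ on $i\mathfrak k$ defines a closed invariant $3$-form $\beta$ on $S/K$. For a homomorphism $\tau:\Gamma\to S$, let $\beta(\tau)\in H^3(X,\mathbb R)$ be the class of $h^*\beta$, where $h:\tilde X\to S/K$ is any smooth $\tau$-equivariant map. Reznikov [Re] proved that
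\[
\beta(\tau)=0\quad\text{if $X$ is projective.}\tag{$*$}
\]
We use this only for Zariski dense $\tau$. In that case $h$ can be taken harmonic [Co]. Then $dh$ maps $T^{1,0}$ and $T^{0,1}$ into abelian subspaces [Sa], and $h^*\beta$ vanishes pointwise.

\begin{theorem}
There are an ideal $\fa\subset\fl$ and a dense open set $U\subset\tilde X$ with the following properties.

{\rm(i)} For $\xi\in\fa$ and $x_0\in U$ there is a holomorphic vector field $v_\xi$ near $x_0$ such that $dH(v_\xi)=\xi\cdot H$ for every equivariant map $H$, wherever $H$ is holomorphic.

{\rm(ii)} Let $p:L\to S$ be a surjective homomorphism onto a group $S$ as above. Assume that $p\sigma(\Gamma)$ is torsion free, that $\beta(p\sigma)\ne0$, and that there is an equivariant map $u:\tilde X\dashrightarrow\PP(V)$ for some nontrivial irreducible $S$-module $V$. Then $dp(\fa)=\fs$.
\end{theorem}

\noindent\emph{Proof.}
For an equivariant map $F$, let $Y_F$ be the Zariski closure of its image. It is irreducible and $L$-stable. By Rosenlicht's theorem [Rs], finitely many invariant rational functions separate the orbits in a dense open subset of $Y_F$. Composition with $F$ embeds the field of invariants into the field of meromorphic functions on $X$, whose transcendence degree is at most $\dim X$. Hence
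\[
\dim Y_F\le\dim L+\dim X .
\]
Choose $F_0:\tilde X\dashrightarrow\PP(V_0)$ with $\dim Y_{F_0}$ maximal, and let $r$ be its generic rank. Put
\[
F(x)=\bigl(F_0(x),\,dF_0(T_x\tilde X)\bigr).
\]
This is a meromorphic map into the variety of tangent $r$-planes of $\PP(V_0)$, which is a flag variety of $V_0$. Thus $F$ is an equivariant map. By maximality, $Y_F\to Y_{F_0}$ is generically finite.

Let $Y\subset Y_F$ be the open $L$-stable set of smooth points which lie over smooth points of $Y_{F_0}$ and at which this projection is \'etale. Each $y\in Y$ is an $r$-plane tangent to $Y_{F_0}$, since this holds on a Zariski dense subset. Lifting that plane to $T_yY$, we obtain an $L$-invariant subbundle $D\subset TY$.

Let $U$ be the set of points at which $F_0$ is holomorphic of rank $r$ and $F$ takes its value in $Y$. It is obtained by successively removing proper closed analytic subsets. So it is open, dense and connected, and it is $\Gamma$-invariant. By construction,
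\[
dF(T_x\tilde X)=D_{F(x)}\qquad(x\in U).
\]
Let $\mathcal A\subset\mathcal O_U\otimes\fl$ be the annihilator of $F$ modulo $D$, that is, the kernel of
\[
\mathcal O_U\otimes\fl\longrightarrow F^*(TY/D),\qquad a\longmapsto a\cdot F .
\]
It is a coherent sheaf. The next lemma plays the part of Lemma 1.2 of [BHN].

\begin{lemma}
If $a$ is a local section of $\mathcal A$ and $v$ is a local holomorphic vector field, then $v(a)$ is a section of $\mathcal A$.
\end{lemma}

\begin{proof}
Let $\theta$ be a local holomorphic $1$-form on $Y$ which vanishes on $D$. Then $F^*\theta=0$, and so $F^*d\theta=0$. Since $D$ is invariant, the Lie derivative
\[
\mathcal L_\xi\theta=d(\xi\rfloor\theta)+\xi\rfloor d\theta\qquad(\xi\in\fl)
\]
also vanishes on $D$. Evaluating it on $dF(v)$ gives
\[
v\bigl(\theta(\xi\cdot F)\bigr)=-d\theta\bigl(\xi\cdot F,dF(v)\bigr).
\]
Expand $a$ in a basis of $\fl$ and apply $v$ to the identity $\theta(a\cdot F)=0$. We get
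\[
\theta\bigl(v(a)\cdot F\bigr)=d\theta\bigl(a\cdot F,dF(v)\bigr).
\]
Both arguments on the right lie in the image of $dF$, so the right side is zero. As $\theta$ was arbitrary, $v(a)\cdot F$ lies in $D$.
\end{proof}

\begin{proof}[End of the proof of Theorem 1.1]
For $x\in U$ let $\fa_x=\{a(x):a\in\mathcal A_x\}$. By the lemma, every Taylor coefficient of a germ $a\in\mathcal A_x$ belongs to $\fa_x$. Hence $\mathcal A_x\subset\mathcal O_x\otimes\fa_x$, and equality holds by Nakayama's lemma. Since $\mathcal A$ is coherent and $U$ is connected, $\mathcal A=\mathcal O_U\otimes\fa$ for a fixed subspace $\fa\subset\fl$. This subspace is stable under $\Ad\sigma(\Gamma)$, hence under $\Ad L$, so it is an ideal. At the points where the bundle map defining $\mathcal A$ has maximal rank,
\[
\xi\cdot F(x)\in D_{F(x)}\iff\xi\in\fa .\tag{1}
\]

Let $H$ be any equivariant map. By maximality, $Y_{(F,H)}\to Y_F$ is generically finite, so its differential is injective at a general point. The vectors $d(F,H)(v)$ and $\xi\cdot(F,H)(x)$ are both tangent to $Y_{(F,H)}$. Therefore, for $x$ in a dense open set and all $v\in T_x\tilde X$, $\xi\in\fl$,
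\[
dF(v)=\xi\cdot F(x)\ \Longrightarrow\ dH(v)=\xi\cdot H(x).\tag{2}
\]
If $\xi\in\fa$, we can solve $dF(v_\xi)=\xi\cdot F$ holomorphically near any point of $U$, because $dF$ maps onto $F^*D$. Now (2) and continuity give (i).

To prove (ii), suppose that the ideal $dp(\fa)$ of $\fs$ is zero. Take an algebraic reduction of $X$ (see [U]). It consists of a smooth modification $X'\to X$ and a surjective holomorphic map $f:X'\to B$ with connected fibres, where $B$ is a projective manifold and every meromorphic function on $X$ comes from $B$. We have $\pi_1(X')=\Gamma$, and we regard $F$, $u$ and $f$ as maps on the universal covering $\tilde X'$.

Let $x$ be a general point and $v\in\ker df_x$. Then $dF(v)$ kills the invariant rational functions which separate general orbits in $Y$. So it is tangent to the orbit: $dF(v)=\xi\cdot F(x)$ with $\xi\in\fl$. By (1), $\xi\in\fa$. By (2), $du(v)=\xi\cdot u(x)=0$. Hence $du$ vanishes on $\ker df$ wherever $u$ is holomorphic and $f$ is a submersion.

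Let $B^\circ\subset B$ be a dense Zariski open set over which $f$ is a smooth fibre bundle. The image $\Lambda\subset\Gamma$ of the fundamental group of a fibre is a normal subgroup, because $\pi_1(f^{-1}B^\circ)\to\Gamma$ is onto. It preserves each component of the preimage of such a fibre in $\tilde X'$. On each component $u$ is constant outside its indeterminacy set. Thus $p\sigma(\Lambda)$ fixes $Y_u$ pointwise. The pointwise stabilizer of $Y_u$ is a closed normal subgroup of $S$. It is not $S$, since $V$ has no invariant line, so it is finite. As $p\sigma(\Gamma)$ is torsion free, $p\sigma(\Lambda)=1$. Consequently $p\sigma$ induces a homomorphism $\tau:\pi_1(B^\circ)\to S$ with the same image.

The kernel of $\pi_1(B^\circ)\to\pi_1(B)$ is normally generated by meridians of the divisorial components $E$ of $B\setminus B^\circ$. Some component of the divisor $f^{-1}(E)$ dominates $E$. Take a small disc transversal to it at a general point. Its boundary is contractible in $X'$ and projects to a positive power of a meridian of $E$. So $\tau$ sends this meridian to an element of finite order, hence to $1$, and $\tau$ is defined on $\pi_1(B)$.

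By ($*$), the pullback $f^*\beta(\tau)$ of $\beta(p\sigma)$ to $X'$ is zero. But $H^3(X,\mathbb R)\to H^3(X',\mathbb R)$ is injective. This contradicts $\beta(p\sigma)\ne0$.
\end{proof}

We now use the fields $v_\xi$ to bound orders of vanishing. Embed $L$ in some $SL_d(\C)$, and let $W_m$ be the space of restrictions to $L$ of the polynomials of degree at most $m$ in the matrix entries. The group acts on $W_m$ by $(g\cdot P)(h)=P(hg)$.

\begin{theorem}
Assume that $\fa=\fl$, and let $x_0\in U$. There is an integer $C$ such that, for every $m\ge1$ and every nonzero holomorphic equivariant map $F:\tilde X\to W_m$, the scalar function $x\mapsto F(x)(e)$ vanishes at $x_0$ to order at most $Cm$.
\end{theorem}

\begin{proof}
We first bound the order of the vector valued map $F$. Give $W_m$ the quotient of the supremum norm on the unit ball of matrices, for the operator norm $|\cdot|$. Then $\|g\cdot P\|\le\max(1,|g|)^m\|P\|$.

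Choose a compact set $Q\ni x_0$ with $\Gamma Q=\tilde X$, and a relatively compact domain $\Omega\supset Q$. Finitely many translates of $Q$ cover $\Omega$. So the plurisubharmonic function
\[
\varphi=\frac1m\Bigl(\log\|F\|-\sup_\Omega\log\|F\|\Bigr)
\]
satisfies $\varphi\le0$ on $\Omega$ and $\sup_Q\varphi\ge-c$, with $c$ independent of $m$ and $F$. Such functions form a relatively compact subset of $L^1_{\rm loc}(\Omega)$ (see [H, \S3.2]), and so their Lelong numbers at $x_0$ are bounded. Hence $\operatorname{ord}_{x_0}F\le C_1m$ for some integer $C_1$.

By B\'ezout's theorem, a nonzero $P\in W_m$ vanishes at $e$ to order at most $C_2m$, where $C_2$ is the degree of the affine variety $L$. Therefore the functionals
\[
P\longmapsto(\xi_l\cdots\xi_1\cdot P)(e),\qquad \xi_i\in\fl,\quad 0\le l\le C_2m,
\]
span $W_m^*$. Put $f(x)=F(x)(e)$. By Theorem 1.1(i), near $x_0$ we have
\[
\bigl(\xi_l\cdots\xi_1\cdot F(x)\bigr)(e)=(v_{\xi_1}\cdots v_{\xi_l}f)(x).
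\]
Each vector field lowers the order of a zero by at most one. Thus $\operatorname{ord}_{x_0}F\ge\operatorname{ord}_{x_0}f-C_2m$, and we may take $C=C_1+C_2$.
\end{proof}

\section{Obstructions to jumps of the complex structure}

We write $X_k\to X$ when $X_k=(M,J_k)$ and $X=(M,J)$ are complex structures on one compact connected manifold $M$, and $J_k\to J$ in the $C^\infty$ topology. Norms refer to fixed metrics on $M$ and on the bundles involved. The elliptic estimates for $\bar\partial$ are uniform in $k$. Hence a sequence of $J_k$-holomorphic functions, forms or vector fields on $\tilde M$ which is bounded in $L^2_{\rm loc}$ has a subsequence converging in $C^\infty_{\rm loc}$ to a $J$-holomorphic limit. We pass to such subsequences without comment.

Let $G$ be a simply connected complex Lie group of dimension $n\ge1$ which is \emph{perfect}, meaning $\fg=[\fg,\fg]$, and let $\Gamma$ be a discrete cocompact subgroup. The radical of $G$ is nilpotent, so $G$ is a linear algebraic group. Moreover $\Gamma$ is Zariski dense: the quotient of $G$ by its Zariski closure is compact, hence a flag variety, and it carries an invariant probability measure, hence is a point. We fix a nonzero bi-invariant holomorphic $n$-form $\omega$ on $G$.

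\begin{theorem}
Let $G$ be perfect and let $X_k\to X$. Assume that there are biholomorphisms $X_k\to\Gamma\backslash G$ which induce, up to conjugation, one and the same isomorphism of fundamental groups. Then $X$ is biholomorphic to $\Gamma\backslash G$.
\end{theorem}

\noindent\emph{Proof.}
Identify $\pi_1(M)$ with $\Gamma$. We have biholomorphisms
\[
\Phi_k:(\tilde M,J_k)\to G,\qquad \Phi_k(\gamma x)=\gamma\,\Phi_k(x).
\]
For $\xi\in\fg$, let $\lambda^k_\xi$ be the pullback by $\Phi_k$ of the right invariant holomorphic vector field $g\mapsto\xi g$. Then $\gamma_*\lambda^k_\xi=\lambda^k_{\Ad(\gamma)\xi}$. So $\lambda^k$ is a holomorphic isomorphism $\mathcal G\to TX_k$, where $\mathcal G$ is the flat bundle on $M$ defined by the adjoint representation.

\begin{lemma}
The sequence $\lambda^k$ is bounded in $L^2(M)$.
\end{lemma}

\begin{proof}
We apply \S1 with $L=G$ to a finite covering of $X$. By Selberg's lemma, we may choose it so that its fundamental group has torsion free image in each of the finitely many adjoint simple quotients $p:G\to S$. Let us check the other two hypotheses of Theorem 1.1(ii).

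The class $\beta(p|_\Gamma)$ is represented on $\Gamma\backslash G$ by the left invariant form pulled back from $S/K$. Suppose that this form is exact. Averaging over $\Gamma\backslash G$ shows that it is exact in the cochain complex of the real Lie algebra $\fg$. Since $\fg\to\fs$ splits, the same holds for the real Lie algebra $\fs$. On the complexification $\fs\oplus\fs$, with $\mathfrak k\otimes\C$ as the diagonal, the form is a nonzero multiple of
\[
\kappa([a-a',b-b'],c-c').
\]
Its restriction to $\fs\oplus0$ is the Cartan cocycle, which is not exact. So the class is nonzero, and it stays nonzero on finite coverings.

For $0\neq\eta\in\fs$, the maps $x\mapsto\Ad(p\Phi_k(x))\eta$ are nonzero holomorphic sections over $X_k$ of one flat bundle. After normalization they converge to a nonzero section over $X$, which gives an equivariant map into $\PP(\fs)$.

Hence $\fa$ maps onto every simple quotient of $\fg$. The perfect Lie algebra $\fg/\fa$ then has no simple quotient, so $\fa=\fg$ and Theorem 1.3 applies.

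Suppose now that $\|\lambda^k\|\to\infty$ along a subsequence. Then $\lambda^k/\|\lambda^k\|$ converges to a holomorphic map $\mu:\mathcal G\to TX$ with $\mu\ne0$. For each $m$, the maps
\[
F(x)=\Phi_k(x)\cdot P,\qquad P\in W_m,
\]
form a space of dimension $\dim W_m$ of holomorphic sections over $X_k$ of the flat bundle with fibre $W_m$. They satisfy $dF(\lambda^k_\xi)=\xi\cdot F$. Take orthonormal bases of these spaces and a diagonal subsequence. In the limit we obtain spaces $H_m$ of holomorphic equivariant maps $\tilde X\to W_m$ such that
\[
\dim H_m=\dim W_m\ge\binom{m+n}{n},\qquad dF(\mu_\xi)=0\quad(F\in H_m,\ \xi\in\fg).
\]
The inequality holds because $n$ of the matrix entries are algebraically independent on $G$.

Choose $x_0\in U$ and $\xi$ with $\mu_\xi(x_0)\ne0$, and coordinates at $x_0$ in which $\mu_\xi=\partial/\partial z_1$. For $F\in H_m$ the function $F(\cdot)(e)$ depends only on $z_2,\dots,z_n$. By Theorem 1.3, its jet of order $Cm$ determines $F$. Therefore
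\[
\binom{m+n}{n}\le\binom{Cm+n-1}{n-1}
\]
for all $m$, which is false for large $m$.
\end{proof}

\begin{proof}[End of the proof of Theorem 2.1]
By the lemma, $\lambda^k$ converges to some $\lambda$. The forms $\omega_k=\Phi_k^*\omega$ descend to $M$. They are bounded in $L^2$, since $|\int_M\omega_k\wedge\bar\omega_k|$ is the volume of $\Gamma\backslash G$. So they converge too. For a suitable basis $\xi_1,\dots,\xi_n$ of $\fg$ we have
\[
\omega_k(\lambda^k_{\xi_1},\dots,\lambda^k_{\xi_n})=1 .
\]
This identity passes to the limit, so $\lambda$ is invertible at every point.

Compose $\Phi_k$ with a right translation so that $\Phi_k(x_1)=e$ for a fixed $x_1\in\tilde M$. This does not change $\lambda^k$. The forms $d\Phi_k\,\Phi_k^{-1}=(\lambda^k)^{-1}$ converge. Integrating along paths, we see that $\Phi_k$ converges to a local biholomorphism $\Phi:\tilde X\to G$. It is equivariant, and so descends to a covering $X\to\Gamma\backslash G$ which is an isomorphism on fundamental groups. This covering is a biholomorphism.
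\end{proof}

For the rest of this section, $G=SL_2(\C)$ and $\Gamma$ is torsion free. Let $\HH$ be hyperbolic $3$-space. A homomorphism $\rho:\Gamma\to G$ is \emph{admissible} if the action $g\mapsto\gamma g\rho(\gamma)^{-1}$ on $G$ is properly discontinuous and cocompact. The quotient $M(\rho)$ is then called a \emph{Ghys manifold}. We use two known results.

\smallskip
(A) (Gu\'eritaud and Kassel [GK].) $\rho$ is admissible if and only if there is a $\rho$-equivariant map $\HH\to\HH$ with Lipschitz constant less than $1$. This is an open condition on $\rho$.

(B) (Tholozan [T1].) If a discrete subgroup of $G\times G$ acts properly discontinuously and cocompactly on a nonempty domain in $G$, then that domain is $G$.

\begin{theorem}
If $X_k\to X$ and each $X_k$ is biholomorphic to some $M(\rho_k)$, then $X$ is biholomorphic to $M(\rho)$ for an admissible $\rho$.
\end{theorem}

\begin{proof}
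By Mostow rigidity $\operatorname{Out}(\Gamma)$ is finite. So we may identify $\pi_1(M)$ with $\Gamma$ and assume that there are biholomorphisms $\Phi_k:(\tilde M,J_k)\to G$ with
\[
\Phi_k(\gamma x)=\gamma\,\Phi_k(x)\rho_k(\gamma)^{-1}.
\]
Define $\lambda^k:\mathcal G\to TX_k$ and $\omega_k$ as before. The bundle $\mathcal G$ does not depend on $\rho_k$.

\smallskip
\emph{Step 1. A limit of the maps $\Phi_k$.}
By (A), the translation length of $\rho_k(\gamma)$ is at most that of $\gamma$. Hence $\tr\rho_k(\gamma)$ is bounded for each $\gamma$. Let $\gamma_1,\dots,\gamma_l$ generate $\Gamma$, and let $R$ be the finite set of products $\gamma_{i_1}\cdots\gamma_{i_t}$ with $t\ge0$ and $i_1<\dots<i_t$. In $SL_2(\C)$ we have
\begin{gather*}
a^{-1}=\tr a-a,\qquad a^2=(\tr a)a-1,\\
ab+ba=(\tr a)b+(\tr b)a+\tr ab-\tr a\tr b .
\end{gather*}
These identities give $\rho_k(\gamma)=\sum_{w\in R}c_k(\gamma,w)\rho_k(w)$, with coefficients bounded in $k$.

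Let $\Omega\subset\tilde M$ be a relatively compact open set whose translates cover $\tilde M$, and put $\Omega'=\bigcup_{w\in R}w^{-1}\Omega$. Choose $g_k\in GL_2(\C)$ so that the two columns of $s_k=\Phi_kg_k$ are orthonormal in $L^2(\Omega')$. Put $\rho_k'=g_k^{-1}\rho_kg_k$. Then
\[
\gamma\,s_k(\gamma^{-1}x)=s_k(x)\rho'_k(\gamma)=\sum_{w\in R}c_k(\gamma,w)\,w\,s_k(w^{-1}x).
\]
So $s_k$ is bounded in $L^2(\gamma^{-1}\Omega)$ for every $\gamma$. It converges to a holomorphic matrix valued map $s$ whose columns $s^1,s^2$ are linearly independent over $\C$. Taking scalar products with the columns in the first equality, we see that $\rho'_k$ converges to some $\rho'$, and
\[
s(\gamma x)=\gamma\,s(x)\rho'(\gamma)^{-1}.
\]

\emph{Step 2. The volumes are bounded.}
We use the sphere bundle of [GK] and [T2]. For any $\rho:\Gamma\to G$ define a smooth $\rho$-equivariant map $h_\rho:\HH\to\HH$ by projecting $\sum_\gamma\chi(\gamma^{-1}y)\rho(\gamma)o$ radially to the hyperboloid. Here $o\in\HH$ is fixed, and $\chi\ge0$ is smooth, compactly supported, and positive on a fundamental domain. The closed manifold
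\[
Z_\rho=\Gamma\backslash\{(y,g)\in\HH\times G:\ g\,h_\rho(y)=y\}
\]
is an $S^3$-bundle over $\Gamma\backslash\HH$. If $\rho$ is admissible, the projection $Z_\rho\to M(\rho)$ is a homotopy equivalence, since its equivariant lift is one. So the volume of $M(\rho)$ is $|\int_{Z_\rho}\omega\wedge\bar\omega|$. This expression is continuous in $\rho$ on all of $\operatorname{Hom}(\Gamma,G)$. As $\rho'_k$ converges, the volumes of the $X_k$ are bounded.

An $S^3$-bundle over a $3$-manifold has a section. Therefore the volume class of $\Gamma\backslash\HH$ has nonzero pullback to $M$. In other words, the class $\beta$ of the inclusion $\Gamma\subset G$ is nonzero on $X$.

\smallskip
\emph{Step 3. The sequence $\lambda^k$ is bounded.}
Otherwise we obtain $\mu\ne0$ as in Lemma 2.2. Since $ds_k(\lambda^k_\xi)=\xi s_k$, we get $ds(\mu_\xi)=0$. So $s$ has rank at most $2$ everywhere. The function $\det s$ is constant.

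Suppose $\det s\ne0$. Choose convergent square roots $\delta_k\to\delta$ of the constants $\det s_k$. Each $s_k/\delta_k$ is a diffeomorphism $\tilde M\to G$. The integral of $(s_k/\delta_k)^*\omega$ over a fixed generator of $H_3(\tilde M,\mathbb Z)$ is thus $\pm\int_{SU(2)}\omega\ne0$. This is impossible, because $(s/\delta)^*\omega=0$.

Suppose $\det s=0$. Then $s^2=\phi s^1$ for a nonconstant meromorphic function $\phi$ on $\tilde X$, and $u=[s^1]$ is an equivariant map into $\PP^1$. Let $L$ be the identity component of the Zariski closure of $\{(\gamma,\rho'(\gamma))\}$ in $G\times G$. The first projection $p:L\to G$ is onto.

We claim that $\fl\supset\fg\oplus0$. If not, $\fl\cap(\fg\oplus0)$ is a proper ideal of $\fg$, hence zero, and $\fl$ is the graph of an automorphism of $\fg$. This automorphism is inner, so $\rho'(\gamma)=\pm b\gamma b^{-1}$ for some $b\in G$. By Weil's local rigidity theorem [W], for large $k$ also $\rho'_k(\gamma)=\pm b_k\gamma b_k^{-1}$. Then the point $b_k^{-1}$ has a finite orbit, although $\rho'_k$ is admissible. This proves the claim.

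Apply Theorem 1.1 to a finite covering of $X$ whose fundamental group maps into $L$. By Step 2, $dp(\fa)=\fg$, and hence
\[
\fa\supset[\fa,\fg\oplus0]=\fg\oplus0 .
\]
At a general point $x$, the image of $ds$ therefore contains all the matrices $\xi s(x)$, $\xi\in\fg$. These form the plane $\{(z,\phi(x)z):z\in\C^2\}$. The image is not contained in this plane, because
\[
ds^2-\phi\,ds^1=s^1d\phi\ne0 .
\]
So $s$ has rank $3$ at $x$, a contradiction.

\smallskip
\emph{Step 4. Conclusion.}
By Steps 2 and 3, the end of the proof of Theorem 2.1 applies. After right translations, which conjugate the $\rho_k$, the maps $\Phi_k$ converge to a local biholomorphism $\Phi:\tilde X\to G$. Then $\rho_k(\gamma)=\Phi_k(\gamma x_1)^{-1}\gamma$ converges to some $\rho(\gamma)$, and $\Phi(\gamma x)=\gamma\,\Phi(x)\rho(\gamma)^{-1}$. A local diffeomorphism which is a $C^1_{\rm loc}$ limit of injective maps is injective. So $\Gamma$ acts properly discontinuously and cocompactly on the domain $\Phi(\tilde X)$. By (B) this domain is $G$. Thus $\rho$ is admissible and $X\cong M(\rho)$.
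\end{proof}

\noindent{\sc Remark.}
Result (B) concerns limits within the space of $(G\times G,G)$-structures. In Theorem 2.3 only the complex structures are assumed to converge, and Step 3 shows that the geometric structures converge with them. For groups which are not perfect, the analogous statement can fail; see item 4 below.

\section{Applications}

Throughout, $(X_t)_{t\in\Delta}$ is a holomorphic family of compact complex manifolds over a disc.

\smallskip
1. Let $G$ be perfect, and suppose that $X_t\cong\Gamma\backslash G$ for all $t$ in a connected open set $\Delta'\subset\Delta$. By the theorem of Fischer and Grauert [FG], the family is locally trivial over $\Delta'$. Hence the biholomorphisms can be chosen to induce a single isomorphism of fundamental groups. By Theorem 2.1, $X_t\cong\Gamma\backslash G$ on the closure of $\Delta'$ in $\Delta$. In particular, \emph{if $X_t\cong\Gamma\backslash G$ for all $t\ne0$, then $X_0\cong\Gamma\backslash G$.}

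\smallskip
2. A \emph{deformation in the large} of $X$ is a manifold joined to $X$ by a finite chain of holomorphic families over connected complex spaces. Any two points of such a space are joined by a chain of discs, so families over discs suffice. \emph{For a compact complex parallelizable manifold $X$ the following are equivalent:}

(a) \emph{$b_1(X)=0$;}

(b) \emph{every small deformation of $X$ is biholomorphic to $X$;}

(c) \emph{every deformation in the large of $X$ is biholomorphic to $X$.}

\noindent
The equivalence of (a) and (b) is Winkelmann's theorem [Wi], and (c) implies (b). Assume (a) and (b), and write $X=\Gamma\backslash G$. A nonzero character of $\fg$ would give a closed holomorphic $1$-form which is not exact, so $G$ is perfect. In any family over a disc, the set $\{t:X_t\cong X\}$ is open by (b). Each of its components is closed by item 1. This proves (c).

Thus $\Gamma\backslash G$ is rigid in the large for every cocompact lattice in a complex semisimple group without a factor $SL_2(\C)$. The same holds for $\Gamma\backslash SL_2(\C)$ when $\Gamma\backslash\HH$ is a rational homology sphere.

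\smallskip
3. Let $\Gamma\subset G=SL_2(\C)$ be torsion free, with any first Betti number. \emph{If $X_0\cong\Gamma\backslash G$, then every $X_t$ is a Ghys manifold.}

Call a \emph{frame} on $X_t$ a holomorphic isomorphism $\lambda:\mathcal G\to TX_t$ such that $[\lambda_\xi,\lambda_\eta]=-\lambda_{[\xi,\eta]}$. Integration of $\lambda^{-1}$ gives a local biholomorphism $\Phi:\tilde X_t\to G$ with $\Phi(\gamma x)=\gamma\,\Phi(x)\rho(\gamma)^{-1}$ for some $\rho$. Call the frame \emph{complete} if $\Phi$ is bijective, or equivalently if $\rho$ is admissible. Completeness is an open condition by (A). It is a closed condition by (B), as in Step 4. By Ghys's theorem [Gh], $X_t$ has a complete frame for all small $t$.

By Grauert's semicontinuity theorem, every $X_t$ then has a nonzero holomorphic $3$-form. Pairing this form with $\det\lambda$ gives a constant, so $\lambda$ is an isomorphism as soon as $\det\lambda\not\equiv0$. The direct images on $\Delta$ of the bundles in which $\lambda$, its brackets and its determinant take values are free. They commute with base change outside a discrete set $\Sigma$. In terms of bases, the conditions on $\lambda$ are polynomial, with coefficients holomorphic in $t$. Thus the frames over $\Delta\setminus\Sigma$ are parametrized by $Z\setminus A$, where $Z$ and $A$ are closed analytic subsets of some $\Delta\times\PP^N$.

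Since $Z$ has countably many irreducible components, one of them, say $Z_1$, contains complete frames over two different values of $t$. By the proper mapping theorem, $Z_1$ maps onto $\Delta$. The set $Z_1\setminus A$ is connected, so it consists of complete frames. It is dense in $Z_1$, so $X_t$ is a Ghys manifold for a dense set of $t$. Theorem 2.3 gives the remaining $t$.

\smallskip
4. Theorem 2.1 does not hold for all $G$; in fact \emph{a limit of parallelizable manifolds need not be parallelizable.} On $\PP^1$ consider the extensions
\[
0\to\mathcal O(-1)\to\mathcal V_t\to\mathcal O(1)\to0
\]
with class $t\in H^1(\PP^1,\mathcal O(-2))\cong\C$. The bundle $\mathcal V_t$ is trivial for $t\ne0$. Pull it back by a nonconstant map from an elliptic curve $E$, let $P_t$ be the bundle of unimodular frames, and put $X_t=P_t/\Gamma$ for a cocompact lattice $\Gamma\subset SL_2(\C)$. For $t\ne0$ we get the parallelizable manifold $E\times SL_2(\C)/\Gamma$. The adjoint bundle of $P_0$ contains the pullback of $\mathcal O(2)$. Its sections give nonzero holomorphic vector fields on $X_0$ which have zeros, so $X_0$ is not parallelizable.

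\smallskip
5. One question remains when $G=SL_2(\C)$ and $b_1(\Gamma)>0$. Item 3 treats a single family through $\Gamma\backslash G$, and we have not shown that chains of families lead only to Ghys manifolds. By Theorem 2.3 this is now a local question: whether every small deformation of each $M(\rho)$ in the deformation class is again a Ghys manifold.

\end{document}
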